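# Symplectic resolutions in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the 4d conical symplectic singularities that admit a projective symplectic resolution and that have either a Hamiltonian circle action or a symplectic form of weight one. Besides the Nakajima quiver varieties listed by Lewis and Shlykov, there are exactly nine infinite series and nine sporadic singularities. We show that each exists and that no two are isomorphic. Three of the sporadic singularities are constructed by explicit flips of contact threefolds.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Circle actions. 4. Weighted surfaces. 5. The classification. 6. Existence.

## 1. Introduction

Let $X$ be a conical symplectic singularity of dimension four. Thus $\mathbb C^\times$ acts faithfully, grading $\mathbb C[X]$ positively, and the symplectic form $\omega$ has some weight $\ell>0$. We call $X$ *resolvable* if it has a projective symplectic resolution $Y\to X$. By Kaledin's conjecture, proved in [XZ26], these cones are the formal local models for birational contractions of holomorphic symplectic fourfolds. In dimension two, the corresponding list consists of the Kleinian singularities.

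In dimension four, classifications are known within particular classes, such as isolated singularities [WW03] and hypertoric varieties [Nag21]. Lewis and Shlykov [LS25] treat quiver varieties as a step towards the general problem; see also [HO13] for the underlying roots.

Here we do not assume that $X$ comes from any construction. We assume only that $\ell=1$, or that $X$ has a *circle action*, meaning a faithful $\mathbb C^\times$-action preserving $\omega$ and the grading. One of these holds whenever some $\mathbb C^\times$-action commuting with the grading scales $\omega$ with weight one, whether or not that action is contracting.

### 1.1. Main results

The Hamiltonian reduction of $X$ by a circle is a Kleinian singularity, of type $\Phi$ say. The finite stabilisers give a Levi subsystem $J\subset\Phi$, and the circle bundle gives a vector $\xi\perp J$.

**Theorem 1.1.** *The resolvable 4d conical symplectic singularities with a circle action, other than quiver varieties, are in bijection with the entries of Table 1.*

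| $\Phi$ | $J$ | $\xi$ |
|---|---|---|
| $D_{k+2}$, $k\ge3$ | $A_1$ | $(\frac12,\frac12,0^k)$ |
| $D_{r+2k}$, $r\ge1$, $k\ge2$ | $kA_1$ | $((\frac12)^r,0^{2k})$ |
| $D_{2k+3}$, $k\ge1$ | $A_2+kA_1$ | $((\frac16)^3,0^{2k})$ |
| $E_6$ | $A_1$, $2A_1$ or $A_2+A_1$ | unique up to symmetry |
| $E_7$ | $A_1$ or $2A_1$ | unique up to symmetry |

*Table 1. Three series and five sporadic cases. Exponents denote repetition.*

When $\ell=1$, we show that $X$ is the affinisation of the cotangent bundle of an orbifold surface, which we call a *model* of $X$. We describe models by weighted configurations in $\mathbb P^2$. A curve of weight $m$ has orbifold group $\mu_m$. A point of weight $m\ge2$ is blown up, and its exceptional curve has weight $m-1$. Objects of weight one are ignored.

In Table 2, weights are in brackets and the conic or cubic has weight two. The points $p,p'$ are general points of this curve, and $o$ is a general point of the plane.

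**Theorem 1.2.** *The resolvable 4d conical symplectic singularities of weight one with no circle action, other than quiver varieties, are in bijection with the entries of Table 2.*

| Model | Configuration | Range | Diagram |
|---|---|---|---|
| $\mathsf Q_1(b,c)$ | conic, $o[2]$, $p[b]$, line $op\,[c]$ | $b\ge2$, $c\ge1$ | $B_{b+1}+C_c$ |
| $\mathsf Q_1(b,0)$ | $\mathsf Q_1(b,1)$ with $op$ contracted | $b\ge3$ | $B_{b+1}$ |
| $\mathsf Q_2(c)$ | conic, $o[3]$, $p[2]$, line $op\,[c]$ | $c\ge1$ | $F_4+C_c$ |
| $\mathsf Q_3(a,c)$ | conic, $o[a]$, secant $[c]$ through $o$ | $2\le a\le c$ | $C_a+C_c$ |
| $\mathsf Q_4(a)$ | conic, $p[2]$, $p'[a]$, general secant $[2]$ through $p'$ | $a\ge1$ | $C_{a+3}$ |
| $\mathsf N(a)$ | nodal cubic, its node $[a]$ | $a\ge1$ | $C_{a+1}$ |
| $\mathsf Q_2(0)$ | $\mathsf Q_2(1)$ with $op$ contracted | | $F_4$ |
| $\mathsf Q_5$ | conic, $o[2]$, $p[2]$, tangent $[2]$ through $o$ | | $B_5$ |
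| $\mathsf K(2)$ | cuspidal cubic, $p[2]$ | | $B_3$ |
| $\mathsf K(3)$ | cuspidal cubic, $p[3]$ | | $F_4$ |

*Table 2. Six series and four sporadic cases.*

The last column has one component for each 2d leaf. As for subregular Slodowy slices, $B_n$, $C_n$ and $F_4$ denote transversal singularities $A_{2n-1}$, $D_{n+1}$ and $E_6$ with monodromy, and $C_1=A_1$. Quiver varieties in dimension four have no such monodromy [LS25, §4.6], so we obtain an intrinsic test.

**Corollary 1.3.** *Let $X$ be resolvable of weight one with no circle action. Then $X$ is a quiver variety if and only if the exceptional curves have trivial monodromy along every 2d leaf.*

**Remark 1.4.** Some entries are familiar. The quotients $\mathbb C^4/S_3$ and $\mathbb C^4/G_4$ have $J=A_2+A_1$, in $D_5$ and $E_6$ respectively. For large parameters, the series $\mathsf Q_4$ and $\mathsf N$ consist of Coulomb branches. We know no earlier construction of $\mathsf Q_5$, $\mathsf K(2)$ or $\mathsf K(3)$.

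**Remark 1.5.** One case of the general problem remains open, namely $\ell\ge2$ with no circle action. We know no example of this kind, but we have not proved that none exists.

### 1.2. Structure of the paper

Section 2 collects known results, and Section 3 proves Theorem 1.1. In Section 4 we construct models and attach a Dynkin diagram to each. Section 5 uses these diagrams to reduce the possible models to Table 2. Section 6 shows that every entry occurs.

### 1.3. Notation

Resolutions are projective and symplectic. We use the labels $\mathrm I$, $\mathrm{II}$, $\mathrm{III}$ of [LS25, §1.1] for quiver varieties. The star whose three legs have $a,b,c$ nodes, each counting the centre, is $T_{a,b,c}$.

## 2. Preliminaries

**Theorem 2.1** ([WW03], [AW14, §3]). *Any two resolutions of $X$ are joined by Mukai flops of planes over the vertex. Every divisor class without fixed components is semiample on some resolution.*

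**Theorem 2.2** ([Ver00], [Bel09]). *If $G\subset GL_2$ is finite and $T^*\mathbb C^2/G$ is resolvable, then $G$ is one of the reflection groups $\mu_a\times\mu_b$, $G(m,1,2)$, $S_3$, $G_4$.*

Resolvability depends only on the germ at the vertex; see [Nam08, Nam11].

**Lemma 2.3.** *If a fibre of a graded Poisson deformation of $X$ is smooth, or has only transversal $A_1$ singularities, then $X$ is resolvable.*

*Proof.* By [Nam11, Thm. 5.5], after base change the deformation lifts to a locally trivial deformation of a $\mathbb Q$-factorial terminalisation $Y$. The given fibre has a unique projective crepant terminal model, and this is smooth. Hence $Y$ is smooth. ∎

Finally, the maximal tori of automorphisms scaling $\omega$ are conjugate [XZ26, §6]. We may therefore assume that isomorphisms respect these tori.

## 3. Circle actions

In this section we recover $X$ from its family of Hamiltonian reductions. Compare Namikawa's characterisation of hypertoric varieties [Nam26], where the reduction is a point.

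### 3.1. Root data

**Definition 3.1.** Let $\Phi$ be an ADE root system, possibly empty, with weight lattice $P$. Let $J$ be a Levi subsystem with components of type $A$. Let $\lambda\in P/\mathbb ZJ$ have projection $\xi\in J^\perp$, and let $n\ge0$. This datum is *admissible* if the following hold.

- (a) The class of $\lambda$ generates the group $\mathbb Z/p$ of weights modulo roots of each component $A_{p-1}$ of $J$.
- (b) For every root $\gamma$ with $(\gamma,\xi)\ne0$, the component containing $\gamma$ of the Levi subsystem spanned by $J$ and $\gamma$ is some $A_{p+q-1}$. It meets $J$ in $A_{p-1}+A_{q-1}$, where $p,q\ge1$ are coprime, and $(\gamma,\xi)=\pm1/pq$.
- (c) If $n>0$ then $J=\emptyset$. If $n=0$ then $\xi\ne0$.

**Proposition 3.2.** *A circle action on a resolvable $X$ gives an admissible datum, which determines $X$. Every admissible datum with $n=0$ arises.*

*Proof.* Call the circle $H$, and let $\mu$ be its homogeneous moment map. Weights of both signs occur in $\mathbb C[X]$. Otherwise some fixed component of $Y$ would have tangent weights of only one sign, which $\omega$ forbids. So each GIT quotient $N_t=Y/\!/_tH$ is birational to $N=X/\!/H$.

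Let $M_t\subset N_t$ and $M\subset N$ be the zero fibres of $\mu$. Both threefolds have rational singularities, so $H^1(N_t,\mathcal O)=0$ and $\mathbb C[M_t]=\mathbb C[M]$. For general $t$, the surface $M_t$ is a symplectic orbifold with cyclic stabilisers. Hence $M$ is Kleinian, of some type $\Phi$, and $M_t$ is its minimal resolution with a type $A$ subsystem $J$ contracted.

The semistable locus in $Y$ is the $H$-bundle of an orbifold line bundle $\mathcal L$ on $N_t$. Let $\lambda$ be its class. Smoothness of $Y$ gives (a). By Duistermaat–Heckman, $N_t$ is the Poisson deformation of $M_t$ with period $\mu\xi$. The period determines this deformation [Nam08]: it is the Brieskorn–Slodowy family over $\mathbb C\xi$.

As $t$ varies, the polarisation moves along a line $a+t\xi$ in $J^\perp$. The singularities of $M_t$ are the components of $\Phi\cap(a+t\xi)^\perp$. This line crosses $\gamma^\perp$ whenever $(\gamma,\xi)\ne0$, and the quotient can change only at fixed points of $H$.

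An isolated fixed point has coprime weights $\pm p,\pm q$. Its reduction is $A_{p+q-1}$, and the nearby reductions contain one exceptional curve $\mathbb P(p,q)$, on which $\mathcal L$ has degree $\pm1/pq$. A fixed surface has normal weights $\pm1$ and does not change the quotient. This proves (b).

Let $n$ be the number of fixed surfaces. A fixed surface embeds in $M_t$ at its wall, and so equals it. Then $M_t$ is smooth, and $J=\emptyset$. Over the generic point of $M$, the variety $X$ has the form $xy=\mu^n$. Outside the fixed surfaces and their attracting and repelling sets, the unstable loci have codimension two. Therefore

$$\mathbb C[X]=\bigoplus_{m\ge0}H^0(\mathcal L^m)\ \oplus\ \bigoplus_{m<0}\mu^{n|m|}H^0(\mathcal L^m).\tag{1}$$

Thus the datum determines $X$. If $n=0$ and $\xi=0$, then (1) has nonconstant units. This proves (c).

Conversely, take an admissible datum with $n=0$, and a general integral class $a\in J^\perp$. Define $N_t$ and $\mathcal L$ from the Brieskorn–Slodowy family. Let $Y$ be the Proj, with respect to $k\ge0$, of $\bigoplus_{k,m}H^0(\mathcal O(ka)\otimes\mathcal L^m)$. It is covered by the relative spectra of $\bigoplus_m\mathcal L^m$ over the $N_t$.

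These are smooth away from the walls by (a). By (b), each new singularity at a wall is $xy=u^pv^q$, and $\mathcal L$ generates its class group. The Cox ring of this toric singularity is a polynomial ring, so $Y$ is smooth.

The $H$-bundle of $\mathcal L$ over a deformation with period $\mu\,c_1(\mathcal L)$ is symplectic, by the twistor construction of [Kal09]. Its complement in $Y$ has codimension two, so $Y$ is a resolution of the spectrum of (1). Finally, (1) has no nonconstant units, and its invariants under $H\times\mathbb C^\times$ are constants. Its weight cone is therefore strictly convex, which gives a conical grading. ∎

### 3.2. The admissible data

**Lemma 3.3.** *The admissible data of type $D$ or $E$ with $J\ne\emptyset$ are those of Table 1, together with the case $k=1$, $r\ge2$ of its second row.*

*Proof.* We have $n=0$ and $\xi\ne0$.

*Type $D$.* If $J$ contained the subsystem $D_2$ or $D_3$ on the last coordinates, then (b) would make all other coordinates of $\xi$ vanish. So $J$ divides the coordinates into blocks. The coordinates of $\lambda$ lie in $\epsilon+\mathbb Z$, where $\epsilon\in\{0,\frac12\}$.

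By (a), the value of $\xi$ on a block of size $p$ differs from $\epsilon$ by a fraction with denominator exactly $p$. Thus zero blocks have size one if $\epsilon=0$, and size two if $\epsilon=\frac12$. Apply (b) to $e_i+e_j$ within a nonzero block of size $p\ge2$. Up to sign, the value is $\frac12$ with $p=2$ and $\epsilon=0$, or $\frac16$ with $p=3$ and $\epsilon=\frac12$.

If two blocks of sizes $p,q$ are nonzero, the roots $e_i\pm e_j$ force both values to be $\pm1/2pq$. This requires $p=q=1$. The three rows follow.

*Type $E$.* Suppose first that $J$ has two components $A_1$, or a component containing $A_3$. We may view this $2A_1$ or $A_3$ as $D_2$ or $D_3$ inside $D_5\subset E_6$, $D_6\subset E_7$ or $D_8\subset E_8$. By (b), $\xi$ is orthogonal to the roots joining it to the other coordinates, and so to the whole type $D$ subsystem. This excludes $E_8$.

In $E_7$, the vector $\xi$ is half a root and takes the values $\pm\frac12$ on the spinor roots. Hence $J=2A_1$. In $E_6$, it is constant on $16$ spinor roots, so $pq$ divides $16$ and $J$ is $2A_1$ or $A_3$. In the last case, (a) gives half-integral values on the joining roots, a contradiction.

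If $J$ has two components $A_2$, the roots that are not orthogonal to either one span $\Phi$, so $\xi=0$. Three possibilities for $J$ remain.

For $J=A_1$, the vector $\xi$ is minuscule for $J^\perp=A_5,D_6,E_7$. It must take the values $\pm\frac12$ on the representations of dimension $20,32,56$ respectively. The solutions are the first fundamental weights of $A_5$ and $D_6$.

For $J=A_2$ or $A_2+A_1$, consider the $9$, $15$ or $27$ roots projecting to a fixed fundamental weight of $A_2$. The values of $\xi$ on them sum to zero. Up to a common sign, (a) and (b) give the value $-\frac16$ on those not orthogonal to $A_1$, and $\frac13$ on the rest. So $A_1$ is present, and two thirds of these roots are not orthogonal to it. The actual numbers are $6$, $8$ and $12$, leaving only $E_6$.

The same calculations show that the surviving data are admissible. In each case $P/\mathbb ZJ$ is torsion-free, so $\xi$ determines $\lambda$. ∎

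*Proof of Theorem 1.1.* If $J=\emptyset$, then $\xi$ is zero or minuscule. When $\xi=0$, formula (1) gives a product of Kleinian singularities. Otherwise the datum is that of $\mathrm I(\Phi,n)$, with the circle scaling its chain, or the identification of two vertices when $n=0$. So $X$ is a quiver variety.

If $\Phi$ has type $A$, the circle action on $M$ lifts to (1), giving a symplectic action of a rank two torus. The kernel of a tangent weight at a fixed point in $Y$ fixes a surface. For this circle $J=\emptyset$, so again $X$ is a quiver variety.

The remaining data are those of Lemma 3.3, and all occur by Proposition 3.2. Here $M$ has no circle action, so $H$ is unique up to conjugacy and different data give different singularities.

By [LS25], the only quiver varieties with a circle action not yet accounted for are the symmetric squares of the singularities $A_{r-1}$, $r\ge2$. They have $\Phi=D_{r+2}$, $J=A_1$ and $r(r+3)/2$ fixed points, so they are the extra case of the lemma. ∎

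## 4. Weighted surfaces

From now on $\ell=1$. In this section we attach orbifold surfaces to $X$ and find restrictions on them. The cotangent bundle of the minimal fixed component appears in [Živ22], and affinisations of cotangent bundles are studied in [FL25].

### 4.1. Models

Let $S$ be a normal projective surface with weights $m_C\ge1$ on its curves, almost all equal to one. We call $C$ *weighted* if $m_C\ge2$. Away from finitely many points, this defines an orbifold $\mathcal S$ with group $\mu_{m_C}$ along $C$.

Let $U(S,m)$ be the minimal resolution of $T^*\mathcal S$. Over each curve $C$ it has a chain of divisors $D_{C,1},\dots,D_{C,m_C}$, the first being the closure of $T^*S|_C$. The last is ruled by affine lines, and the others by projective lines.

**Definition 4.1.** The pair $(S,m)$ is a *model* of $X$ if $U(S,m)$ is isomorphic in codimension one to a resolution of $X$, compatibly with $\omega$ and the grading.

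Then $\mathbb C[X]=\mathbb C[U(S,m)]$ and $b_2(Y)=\rho(S)+\sum(m_C-1)$.

**Proposition 4.2.** *Every resolvable $X$ of weight one has a model. In any model, $S$ is smooth, and the union $\Delta$ of the weighted curves has only nodes, cusps and tacnodes. Moreover $H^1(S,T_S(-\log\Delta))=0$.*

*Proof.* Tangent weights at fixed points of $Y$ come in pairs $w,1-w$. So the open attracting cell belongs to a fixed surface $S_0$, the *source*, and is isomorphic to $T^*S_0$. Each divisor of $Y$ restricts to a trivial or divisorial valuation of $\mathbb C(S_0)$. Let $S\to S_0$ extract exactly those that are exceptional.

Pull back a very ample system from $S$. It has no fixed components, so by Theorem 2.1 we may assume that it is semiample on $Y$. Let $V$ be the complement of its base locus in the resulting partial resolution of $X$. Then $V\to S$ is affine, and the action contracts $V$ onto $S$.

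At a general point of a curve $C\subset S$, the variety $V$ is smooth or transversally Kleinian. Equivariantly it is $\mathbb C^4/\Gamma$, with weights $(0,0,1,1)$. The group $\Gamma$ preserves the fixed plane and acts on it as a cyclic reflection group. Let $m_C$ be its order. The smooth cover is canonically the cotangent bundle of its fixed locus. So $V=T^*\mathcal S$ away from finitely many fibres, and $(S,m)$ is a model.

The same $V$ can be formed for any model. The local orbifold fundamental group of $\mathcal S$ at a point is the local fundamental group of the smooth locus of $V$, which is finite [Bra21]. By Mumford's smoothness criterion, $\mathcal S$ is locally $\mathbb C^2/G$, and $V$ is locally $T^*\mathbb C^2/G$. Theorem 2.2 now describes $S$ and $\Delta$.

Let $\tilde V\subset Y$ be the preimage of $V$. Its complement has codimension two and is a union of attracting cells. These cells therefore belong to isolated fixed points, and are Lagrangian. Each has two negative normal weights, so the local cohomology of $\mathcal O_Y$ along it has weights at least two. Since $H^1(Y,\mathcal O)=0$, the weight one part of $H^1(V,\mathcal O)$ vanishes. This part is $H^1(S,T_S(-\log\Delta))$. ∎

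We refer to the last statement as *rigidity*.

**Lemma 4.3.** *Lowering a weight in a model gives a model of another resolvable singularity. So does contracting a smooth rational curve of weight one and negative self-intersection.*

*Proof.* Either operation removes the divisor $D=D_{C,m_C}$ from $U(S,m)$. Suppose $D$ were exceptional over $X$. Its affine lines would close up to the contracted curves, so $D\setminus\tilde V$ would dominate a symplectic leaf. This is impossible, as $Y\setminus\tilde V$ is Lagrangian.

Since $X$ is affine, the class of $D$ therefore has no fixed components. Choose $Y$ on which it is semiample. Then $Y\setminus D$ is projective and birational over an affine variety, and its ring of functions is positively graded. ∎

**Corollary 4.4.** *The surface $S$ is $\mathbb P^1\times\mathbb P^1$, or the blow-up of $\mathbb P^2$ in at most four points, no three collinear.*

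*Proof.* It is dominated by the log Fano variety $\operatorname{Proj}\mathbb C[X]$, so it is rational [Zha06]. It has no smooth rational curve of self-intersection below $-1$, since contracting one would give a singular model. Lowering all weights to one gives $H^1(T_S)=0$, which bounds the number of points. ∎

### 4.2. Duality

Choose a blow-down $S\to\mathbb P^2$. We call the blown-up points *marked*, and weight them as in §1.1. Projective duality exchanges marked points with weighted lines, and replaces every other weighted curve by its dual.

**Lemma 4.5.** *Dual configurations are models of the same $X$. Any two models of $X$ are joined by such dualities, for suitable choices of blow-downs.*

*Proof.* Away from their zero sections, the cotangent bundles of the two planes are the same bundle over the flag variety. Each weighted point or curve lifts to a Legendrian curve in the flag variety. Write it locally as $y=z=0$, with $dy$ equal to the contact form along it, and let $f$ be a local unit of weight one.

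If the weight is $m$, the divisors added to $T^*\mathbb P^2$ are the monomial valuations with values $(k,k-1,k-1)$ on $(y,z,1/f)$, for $2\le k\le m$. This is read off from the toric resolution of $A_{m-1}$, and it is symmetric in the two planes.

A model is determined by the function field of a source, as a subfield of $\mathbb C(X)$. A Mukai flop changes this subfield only when the source is the flopped plane, and then it performs a duality. Now apply Theorem 2.1. ∎

### 4.3. The diagram of a model

Let $\mathbb P(Y)$ be the quotient by $\mathbb C^\times$ of the complement of the central fibre. The following families of curves are contracted by $\mathbb P(Y)\to\operatorname{Proj}\mathbb C[X]$.

1. A general point $x$ of a weighted curve $C$ gives a chain $x_1,\dots,x_{m_C-1}$.
2. A general fibre of a conic bundle on $S$ has trivial conormal bundle, so its Legendrian lift is contracted. It meets $x_1$ for every point $x$ where the fibre crosses $\Delta$.
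3. Given a blow-down to $\mathbb P^2$, the tangent to a nonlinear weighted curve at a general point $x$ gives the first curve of a chain in the dual model. It meets $y_1$ for every transversal intersection $y$ with $\Delta$. It also meets $x_2$, if that exists.

The divisors swept out in (2) are used in [HLS20]. For two families $a,b$, let $n(a,b)$ count the curves of $b$ that meet a general curve of $a$ in the ways just listed.

**Lemma 4.6** (compare [Wie03]). *The matrix $2I-n$ is a Cartan matrix of finite type.*

*Proof.* The curves connected to a very general curve lie in one fibre over a 2d leaf, so they form an ADE diagram. The matrix $n$ is its adjacency operator restricted to functions that are constant on families. ∎

Thus the diagram has no cycles, and each component has at most one branch node or multiple edge. We write $a\Rightarrow b$ if $n(a,b)=2$ and $n(b,a)=1$.

For a plane configuration, the node $C$ is the family of curves $x_1$, the node $C^*$ is the family of tangents, and the node $p$ is the pencil of lines through $p$. A marked point or line of weight $m$ starts a chain of $m-1$ nodes. A marked point and a weighted line are joined exactly when they are not incident.

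## 5. The classification

The aim of this section is the following upper bound.

**Proposition 5.1.** *A resolvable $X$ of weight one with no circle action is a quiver variety or has a model in Table 2.*

We discard any configuration preserved by a $\mathbb C^\times$. The simply laced cases receive provisional labels from [LS25], which we justify in §5.5.

### 5.1. The quadric

Let $S=\mathbb P^1\times\mathbb P^1$, with rulings $f,g$. If every weighted curve is a fibre, then $X$ is a product of Kleinian singularities. Any other weighted curve $C$ is joined to both $f$ and $g$. So it is unique, and has bidegree $(1,1)$ or $(1,2)$.

In bidegree $(1,1)$, at least three weighted fibres are needed to remove the symmetry. Only one branch node is allowed. Hence $m_C=2$, with two weighted fibres in one ruling and one in the other. If their weights are $a,b,c$, the diagram is $T_{a,b,c+2}$. We obtain $D_{m+2}$ for $m\ge4$, $E_7$ and $E_8$, which we label $\mathrm{II}(m)$, $\mathrm{II}_a$ and $\mathrm{II}_b$.

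In bidegree $(1,2)$, the diagram contains $f\Rightarrow C-g$. So $m_C=2$ and there is at most one weighted fibre. To remove the symmetry, this fibre must exist and avoid the two ramification points. We obtain $B_n$ for $n\ge4$, or $F_4$. These are $\mathsf Q_1(n-1,0)$ and $\mathsf Q_2(0)$.

### 5.2. Cubics

Now consider a plane configuration with a nonlinear weighted curve $C$, of degree $d$ and class $d^*$. A second such curve $C'$ would have $n(C^*,C')\ge2$ and $n(C',C^*)\ge2$, so $C$ is unique. We have

$$n(C^*,C)=d-2,\qquad n(C,C^*)=d^*-2,\qquad n(p,C)=d-\operatorname{mult}_pC,$$

with the dual formula for lines. Thus $(d-2)(d^*-2)\le3$. Up to duality, $C$ is a conic or a singular cubic. A cubic has weight two, since otherwise there is a cycle.

For a nodal cubic we have $C\Rightarrow C^*$. Any weighted line, or any marked point other than the node, adds a second multiple edge. This gives $\mathsf N(a)$.

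For a cuspidal cubic we have $C-C^*$. By Proposition 4.2 and Lemma 4.3, neither the flex tangent nor the cuspidal tangent is weighted. Dually, neither the cusp nor the flex is marked. Every marked point or weighted line therefore adds a multiple edge, which must be double. The cubic alone has a circle action, so there is exactly one. Up to duality it is a general point of $C$, and its weight is at most three. This gives $\mathsf K(2)$ and $\mathsf K(3)$.

### 5.3. Conics

Let $C$ be a conic. A marked point $p\in C$ gives $p-C$, and a marked point $o\notin C$ gives $o\Rightarrow C$. Tangents and secants are joined to $C^*$ in the same way. There are three further restrictions.

- To avoid a cycle, at most one pair of a marked point and a weighted line is non-incident. If there is such a pair, then $m_C=2$.
- A marked point of $C$ lies on at most one weighted line, since triple points are excluded.
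- The tangent at a marked point $p\in C$ is not weighted and contains no other marked point. Otherwise, after lowering the other weights, we could move that line about $p$, or move that point, contrary to rigidity.

By duality, assume that there are at least as many marked points as weighted lines. The edges at $C$ leave four cases.

*Three points on $C$.* Here $C$ is a branch node, so $m_C=2$. A weighted line would be a secant through two of the points, adding a double edge to the same component. So there is none. The dual configuration is the symmetric square of an orbifold line, and $X$ is the symmetric square of a Kleinian singularity.

*Two points on $C$.* There is at most one weighted line, and it contains a marked point. To remove the symmetry it must exist and contain exactly one. The diagram contains
$$p'-C-p-\text{secant}\Rightarrow C^*.$$
It can be extended only at $p'$, giving $\mathsf Q_4(a)$ with $a\ge2$.

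*A point $p$ on $C$ and a point $o$ off it.* The chain $o\Rightarrow C-p$ forces $m_C=2$, and the weights of $(o,p)$ are $(2,b)$ or $(3,2)$. A weighted secant must lie in another component, so it is $op$. With or without it, we get $\mathsf Q_1(b,c)$ or $\mathsf Q_2(c)$. A weighted tangent misses $p$, so it contains $o$ and excludes any other line. The chain
$$o\Rightarrow C-p-\text{tangent}-C^*$$
cannot be extended by raising weights. This gives $\mathsf Q_5$.

*At most one point.* Up to duality, the only cases with no symmetry and a diagram of finite type are a secant through $o$, and a secant missing $p$. They give $\mathsf Q_3(a,c)$, where duality exchanges $a$ and $c$, and $\mathsf Q_4(1)$.

### 5.4. Lines

We may now assume that every plane configuration for $X$ consists of points and lines. Choose one with the largest number $r$ of marked points. By duality there are at most $r$ weighted lines. If $r\le2$, the absence of a $4$-cycle implies that a circle of homologies preserves the configuration.

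**Four points.** A weighted line through fewer than two marked points becomes a conic under a Cremona transformation. So only the ten $(-1)$-curves can be weighted. Each is a section of exactly two of the five conic bundles, and each pair occurs once.

View the weighted curves as the edges of a graph on five vertices. To obtain the diagram, subdivide each edge and attach a chain of $m_C-2$ further nodes at its middle. The diagram is ADE only for the following unions of paths, listed by their edge weights.

| Paths | Diagram | Label |
|---|---|---|
| $(a)$ and $(b)$, $1\le a\le b$ | $D_{a+1}+D_{b+1}+A_1$ | $\mathrm{III}(D_{a+b+2},a)$ |
| $(2,j)$ and $(a)$, $j=2,3,4$, $a\ge1$ | $A_5$, $D_6$ or $E_7$, plus $D_{a+1}$ | $\mathrm{III}(a+3,j+4)$ |
| $(2,2,2)$ or $(2,2,3)$ | $A_7+A_1$ or $D_8+A_1$ | $\mathrm{III}(E_7)$ or $\mathrm{III}(E_8)$ |
| $(2,2,2,2)$ or $(2,2,2,3)$ | $A_9$ or $D_{10}$ | $\mathrm{III}_a$ or $\mathrm{III}_b$ |

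**Three points.** A line through no marked point again becomes a conic. So each weighted curve is a side of the hexagon of $(-1)$-curves, or a smooth fibre of one of the three conic bundles. Fewer than two such fibres leave a symmetry. Three fibres, or two in the same bundle, give a cycle. Hence there are exactly two, $l_1\ni p_1$ and $l_2\ni p_2$, and they give a chain

$$p_2-l_1-p_3-l_2-p_1.\tag{2}$$

By maximality of $r$, each of the two triples of disjoint sides contains at most one weighted curve. Suppose a weighted side were attached to $p_3$. Choose the blow-down that makes it a line. Then $p_3$ lies on no weighted line, and the dual configuration has three marked points and a line missing them all. This was excluded.

So the diagram is a connected ADE diagram containing (2). Its branch node, if any, lies in (2) and is not the middle node. The diagram and the position of (2) determine the model.

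If the diagram continues past an end of (2), choose the blow-down that makes the corresponding side a line. Duality then slides (2) one step in that direction. The condition on the branch node must survive every such slide.

In $D_n$ with $n\ge8$, the chain can slide off the branch node. In $E_6$ and $E_8$, it can always slide until the branch node is in the middle. In $E_7$, the same holds unless the chain ends on the short leg. What remains is one class of models for each of $A_{m+1}$ with $m\ge4$, $D_6$, $D_7$ and $E_7$. We label them $\mathrm I(m)$, $\mathrm I_a$, $\mathrm I_b$ and $\mathrm I_c$.

### 5.5. Recognising quiver varieties

*Proof of Proposition 5.1.* It remains to identify the labelled candidates. Each label is the name of a tree quiver in [LS25], and each occurs once. By the formula after Definition 4.1, the candidate's $b_2$ is one less than the number of vertices of that quiver.

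The corresponding quiver varieties are resolvable, and scaling the reversed arrows gives a conical action of weight one. On a tree, the moment map equations kill all traces of $2$-cycles. Hence $\mathbb C[X]_1=0$, and there is no circle action. By [LS25], these varieties are pairwise non-isomorphic, have no monodromy, and are neither products nor symmetric squares. So each is one of the labelled candidates.

By Kirwan surjectivity [MN18], a quiver with $v$ vertices gives $b_2\le v-1$. For every $v$, we therefore have an injection from these quivers with at most $v$ vertices to the candidates with $b_2\le v-1$. The two finite sets have the same size. Hence every labelled candidate is a quiver variety. ∎

## 6. Existence

We now show that every entry of Table 2 is a model. By Lemma 4.3, it is enough to treat $\mathsf Q_5$, $\mathsf K(3)$, and the series with their last parameter large.

### 6.1. The series

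**Proposition 6.1.** *For large $c$, the configurations $\mathsf Q_1(b,c)$, $\mathsf Q_2(c)$ and $\mathsf Q_3(a,c)$ are models.*

*Proof.* Let $\xi$ be respectively a spinor weight of $\Phi=D_{2b+2}$, the minuscule weight of $E_7$, or the vector weight of $D_{a+2}$. Then $\Phi_0=\Phi\cap\xi^\perp$ is $A_{2b+1}$, $E_6$ or $D_{a+1}$. In each case $\xi=\frac12\sum\gamma_i$, for orthogonal roots $\gamma_i$ whose span contains only the roots $\pm\gamma_i$.

Let $\tilde X=\mathrm I(\Phi,2c-2)$, described by (1). Deform it by using the line $\nu+\mu\xi$, with $\nu$ general among vectors orthogonal to the $\gamma_i$. Also replace $\mu^{2c-2}$ by a general even polynomial of that degree. The quotient threefold now has only ordinary double points, where $\mathcal L$ generates the class group. So the deformation $\tilde X_\nu$ is smooth.

The product of the reflections in the $\gamma_i$ acts on this threefold. It negates $\mu$, inverts $\mathcal L$, and is the identity over $\mu=0$. It therefore lifts to a symplectic automorphism $\sigma$ of the family, which inverts $H$. On a general $H$-orbit over $\mu=0$ it acts as $t\mapsto t_0/t$, so $\sigma^2=1$.

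At a fixed point, $\sigma$ either acts trivially on the reduced tangent plane or exchanges the two weight spaces of $H$. In both cases it is a symplectic reflection. By Lemma 2.3, $X=\tilde X/\sigma$ is resolvable.

On $M=\mathbb C^2/\Gamma$, the sheaf $\mathcal L$ comes from a character trivial on $-1$. Its sections are polynomials of even degree, so the $\sigma$-invariant grading with $\omega$ of weight one is integral.

The fixed locus of $\sigma$ in $\tilde X$ is the leaf closure $M$. So $X$ has two 2d leaves. One has closure $M$ and transversal type $D_{c+1}$, and the other has transversal type $\Phi_0$. For large $c$, no quiver variety has these leaves [LS25, §4.5]. A circle would act trivially on $M$, so it would fix a surface and make $X$ a quiver variety by Section 3.

Proposition 5.1 now places $X$ in Table 2. Every diagram there has $b_2$ nodes, and so accounts for all exceptional divisors. The transversal types identify the entry. ∎

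**Proposition 6.2.** *For large $a$, the configurations $\mathsf Q_4(a)$ and $\mathsf N(a)$ are models.*

*Proof.* For large $n$, consider the Coulomb branches [BFN18] of

$$(G,\mathbf N)=\big(G_2,(\mathbb C^7)^{n}\big),\qquad\big(PGL_3,\mathfrak{pgl}_3^{\,n}\big),\qquad\big(Sp_4,(\mathbb C^4)^{n+1}\big).$$

They have symplectic singularities [Bel23]. By the monopole formula, they are conical of weight one and agree with $\mathbb C[\mathfrak t]^W$ in degrees at most six. So they have no circle action and are pairwise non-isomorphic.

Each is flat over $\mathfrak t/W$. Near the fibre over $t$, it is étale locally the Coulomb branch of $(Z_G(t),\mathbf N^t)$ [Wee20, §2]. The fibres are limits of Lagrangians, so they contain no 2d leaf. Such leaves therefore lie over general points of walls.

Only one orbit of walls gives a singular local model. It is $(GL_2,\mathfrak{sl}_2^{\,n})$ in the first two cases, and $(SL_2\times GL_1,(\mathbb C^2)^{n+1})$ in the third. By [BFN18, Lem. 6.9], there is a single 2d leaf, of transversal type $D_{n+1}$.

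Now give the summands of $\mathbf N$ general masses. The local models become the following:

- a group with the zero representation;
- a torus with part of a basis of its character lattice;
- $GL_2$ with its standard representation;
- $GL_2$ or $SL_2\times GL_1$ with a primitive character.

All have smooth Coulomb branches, so Lemma 2.3 applies. For large $n$, Proposition 5.1 allows only three singularities with this leaf: $\mathrm{II}(n-1)$, $\mathsf Q_4(n-3)$ and $\mathsf N(n-1)$. All three must occur. ∎

### 6.2. Legendrian flips

Let $Z$ be the orbifold quotient of a smooth symplectic fourfold by a weight one action with finite stabilisers. It is a contact orbifold with $-K_Z=2L$, where sections of $L$ are functions of weight one. The *degree* of a curve is its $L$-degree on the stack, and the *order* of a point is that of its stabiliser.

A curve has *type $(a,b)$* if it is a smooth Legendrian $\mathbb P(a,b)$ of degree $-1/ab$. We call two Legendrian branches transversal if their tangent lines differ.

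**Lemma 6.3.** *A curve $f$ of type $(a,b)$ can be flipped to a Legendrian curve $f^+\cong\mathbb P(a+1,b+1)$ of degree $\frac1{(a+1)(b+1)}$. No other curve increases in degree.*

*A smooth Legendrian branch meeting $f$ transversally at a point of order $a$ loses degree $\frac1{a(b+1)}$. It then meets $f^+$ transversally at a point of order $b+1$.*

*Two such branches at distinct points stay apart if $b=a$, and meet transversally if $b=2a$. Two mutually transversal branches at the same point are separated if $a=2b+1$.*

*Proof.* The preimage of $f$ is a Lagrangian $\mathbb C^2\setminus0$, with coordinates $u_1,u_2$ of weights $-a,-b$. The obstructions to identifying its formal neighbourhood with that in its cotangent bundle lie in the weight one part of $H^1(\mathbb C^2\setminus0,\operatorname{Sym}T)$. All weights there are at least $a+b$, so the obstructions vanish.

Let $v_1,v_2$ be the dual coordinates, of weights $a+1,b+1$. The flip replaces $u\ne0$ by $v\ne0$. By Artin's theorem on formal modifications, it exists with an algebraic space as coarse space.

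In the chart $u_1=1$, a transversal branch has parameter $v_2$. The local generators of $L$ before and after the flip differ by $v_2^{1/(b+1)}$, which gives the loss of degree.

If $u_2\sim cv_2^k$, the Legendrian condition gives $v_1\sim c'v_2^{k+1}$, with $c'$ a fixed nonzero multiple of $c$. In the chart $v_2=1$ this reads $v_1\sim c'u_1^j$, where

$$aj=(k+1)(b+1)-(a+1).$$

Equivariance makes $j$ an integer, so $j\ge0$. The three final claims are the cases $(k,j)=(0,0)$, $(0,1)$ and $(1,0)$. ∎

### 6.3. The sporadic singularities

**Proposition 6.4.** *The configurations $\mathsf Q_5$ and $\mathsf K(3)$ are models.*

*Proof.* In both cases $S$ has two weighted curves, each of weight two. Let $Z_0$ be obtained from the projectivised cotangent bundle of $S$ by blowing up their Legendrian lifts in turn, starting with the conic or cubic. Use weight two for the contact conormal direction and weight one for the other. Then $L=L_0-D_1-D_2$, where $L_0$ is the tautological class and $D_1,D_2$ are the exceptional divisors. Moreover $\mathbb C[U(S,m)]=\bigoplus_kH^0(Z_0,kL)$.

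The families of §4.3 sweep out *root divisors* $E_\beta$, ruled by curves of degree zero. There are $\rho(Z_0)-1$ of them, and their Cartan matrix has finite type. So for any ample $A$ there are positive $c_\beta$ and $d$ with

$$dL\equiv A+\sum c_\beta E_\beta.\tag{3}$$

Thus $L$ is big, and every curve of negative degree lies in a root divisor. We will flip components of fibres of the root divisors until $L$ is nef.

We use the same letter for a curve in $S$ and its Legendrian lift. Let $F_x$ be the strict transform of the fibre over $x\in S$. Let $e_x$ and $g_x$ be the fibres of $D_1$ and $D_2$, each a copy of $\mathbb P(1,2)$.

Before the blow-ups, $F_x$ has degree one, and the degree of a smooth curve of $S$ is its self-intersection. Each transversal meeting with a centre subtracts one. The fibre components that meet a flipping curve are all listed below. They come from the tangencies and crossings among the named curves of $S$.

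**The case $\mathsf Q_5$.** Let $C$ be the conic, let $O,P$ be the exceptional curves, and let $M=op$. The weighted tangent $T$ touches $C$ at $\infty$, and the other tangent $T_0$ through $o$ touches it at $0$. Let $T_1$ be the tangent at $p$, and let $N$ join $p$ to $\infty$. Number the points

$$P\cap C,\quad M\cap C,\quad O\cap T,\quad T_1\cap T,\quad T_0\cap O,\quad O\cap M,\quad M\cap P$$

from $1$ to $7$. Let $T'\subset D_2$ be the curve of points of order two. The incidences are

$$e_0-T_0-F_5-O-F_6-M-F_7-P-F_1-T_1-F_4,\qquad F_1-e_1,\qquad M-F_2,$$
$$O-F_3-g_3-T'-g_\infty-e_\infty-F_\infty-N.$$

They are transversal and occur at distinct points, of order one except on $T'$. The curves $T_0,O,M,P$ have degree $-1$. The degrees of $e_\infty$ and $T'$ are $-\frac12$ and $-\frac14$. The other curves $e_x,g_x$ have degree $\frac12$, the curves $F_5,F_6,F_7$ have degree one, and the rest have degree zero.

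Apply Lemma 6.3 in the following order. The last two columns give the new degrees of the curves meeting the flipping curve.

| Flip | $(a,b)$ | At order $a$ | At order $b$ |
|---|---|---|---|
| $T_0,O,M,P$ | $(1,1)$ | $e_0,F_5,F_6,F_7:0$ | $F_1,F_2,F_3:-\frac12$ |
| $F_1,F_2,F_3$ | $(2,1)$ | $P^+,M^+,O^+:0$ | $e_1,g_3:\frac16$; $T_1:-\frac13$ |
| $T_1$ | $(3,1)$ | $F_1^+,e_1:0$ | $F_4:-\frac14$ |
| $F_4$ | $(4,1)$ | $T_1^+:0$ | |
| $e_\infty$ | $(2,1)$ | | $g_\infty:\frac16$; $F_\infty:-\frac13$ |
| $F_\infty$ | $(3,1)$ | $e_\infty^+,g_\infty:0$ | $N:-\frac14$ |
| $N$ | $(4,1)$ | $F_\infty^+:0$ | |
| $T'$ | $(2,2)$ | $g_3:0$ | $g_\infty:-\frac16$ |
| $g_\infty$ | $(3,2)$ | $T'^+:0$ | $F_\infty^+:-\frac18$ |
| $F_\infty^+$ | $(4,2)$ | $g_\infty^+:0$ | $N^+:0$; $e_\infty^+:-\frac1{10}$ |
| $e_\infty^+$ | $(5,2)$ | $F_\infty^{++}:0$; $N^+:-\frac1{15}$ | |
| $N^+$ | $(5,3)$ | | $e_\infty^{++}:0$ |

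**The case $\mathsf K(3)$.** The weighted curves are the cubic $C$ and the exceptional curve $P$. Let $c$ be the cusp, and let $i$ be the flex, with tangent $I$. Let $T_1$ be the tangent at $p$, and let $N=pc$. The other tangent $T_0$ through $p$ touches $C$ at $0$.

Put $1=P\cap C$, $3=T_0\cap P$ and $4=N\cap P$, and let $2$ be the remaining point of $T_1\cap C$. Let $P'\subset D_2$ be the curve of points of order two. The transversal incidences are

$$e_0-T_0-F_3-g_3-P'-g_1-F_1-T_1-F_2,\qquad F_1-e_1,\qquad F_c-N-F_4.$$

The curves $T_0,F_1$ have degree $-1$, the curves $F_c,I$ have degree $-\frac12$, and $P'$ has degree $-\frac14$. All $e_x,g_x$ have degree $\frac12$, and the rest have degree zero.

In addition, $e_c$ and $e_i$ are tangent to $F_c$ and $I$ at their points of order two. In the chart of Lemma 6.3 these branches have $(u_2,v_2,v_1)\sim(t,t^2,t^3)$, so each loses degree $\frac12$.

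| Flip | $(a,b)$ | At order $a$ | At order $b$ |
|---|---|---|---|
| $I,F_c$ | $(2,1)$ | $e_i,e_c:0$ | $N:-\frac13$ |
| $N$ | $(3,1)$ | $F_c^+:0$ | $F_4:-\frac14$ |
| $F_4$ | $(4,1)$ | $N^+:0$ | |
| $T_0,F_1$ | $(1,1)$ | $e_0,e_1,g_1:0$ | $F_3,T_1:-\frac12$ |
| $F_3,T_1$ | $(2,1)$ | $T_0^+,F_1^+:0$ | $g_3:\frac16$; $F_2:-\frac13$ |
| $F_2$ | $(3,1)$ | $T_1^+:0$ | |
| $P'$ | $(2,2)$ | $g_3:0$ | $g_1:-\frac16$ |
| $g_1$ | $(3,2)$ | $P'^+:0$ | $F_1^+:-\frac18$ |
| $F_1^+$ | $(4,2)$ | $g_1^+:0$ | $e_1,T_1^+:-\frac1{10}$ |
| $e_1$ | $(5,2)$ | $F_1^{++}:0$; $T_1^+:-\frac16$ | |
| $T_1^+$ | $(3,2)$ | $e_1^+:-\frac1{18}$ | $F_2^+:0$ |
| $e_1^+$ | $(6,3)$ | | $T_1^{++}:\frac1{28}$; $F_1^{++}:-\frac1{21}$ |
| $F_1^{++}$ | $(7,3)$ | $e_1^{++},T_1^{++}:0$ | $g_1^+:-\frac1{24}$ |
| $g_1^+$ | $(8,3)$ | $F_1^{+++}:0$ | $P'^+:-\frac1{27}$ |
| $P'^+$ | $(9,3)$ | $g_1^{++}:0$ | $g_3:-\frac1{30}$ |
| $g_3$ | $(10,3)$ | $P'^{++}:0$ | $F_3^+:\frac3{22}$ |

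**Nefness.** Let $Z$ be the result in either case. All curves created by the flips have nonnegative degree, and so do all fibre components of root divisors. A whole fibre has degree zero. Hence $L$ is numerically a multiple of the fibre on each root divisor. Adjacent root divisors meet in a horizontal curve, so these multiples have the same sign.

To find the sign, take the divisor of lines through $o$ for $\mathsf Q_5$, or through $p$ for $\mathsf K(3)$. It meets the orbifold locus in only three fibres. These come from $T_0,M,T$ in the first case and from $T_0,N,T_1$ in the second. The tables show that points on the first two fibres have order at most two.

A section therefore has positive orbifold Euler characteristic. It is not Legendrian, so the contact form maps its tangent bundle nontrivially to $L$. Its degree is thus positive. By (3), $L$ is nef on $Z$.

**Projectivity.** The base point free theorem holds for Moishezon spaces, so $L$ is semiample. Thus $X=\operatorname{Spec}\mathbb C[U(S,m)]$ has finite type. Also $Z_0$ is a small modification of a projective crepant model of the log Fano variety $\operatorname{Proj}\mathbb C[X]$. It is therefore a Mori dream space [BCHM10].

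Choose a general ample class
$$A=A_S+\epsilon(L_0-\delta_1D_1-\delta_2D_2),$$
with $A_S$ ample on $S$, and with $\epsilon$ and $\delta_1<\delta_2$ small and positive. Consider the ample models of $A+sL$. As $s$ decreases, they contract the two exceptional divisors and then project to $S$. For $\mathsf Q_5$ we instead take $\delta_2\ll\delta_1$, so that $D_2$ is contracted first. As $s$ increases, they flip curves of negative degree.

In the tables, no curve becomes negative until it has suffered all the losses recorded before its flip, except for $T_1^+$ in $\mathsf K(3)$. Just before $F_1^+$ is flipped, $e_1$ and $T_1^+$ are halves of the root fibres over $P$ and $C$. Since $\delta_1<\delta_2$, the curve $e_1$ is flipped first. So the ample models perform exactly the listed flips, up to reordering disjoint ones.

As in the master space construction of [Tha96], put

$$Y=\operatorname{Proj}\bigoplus_{k\ge0}\Big(\bigoplus_{j\in\mathbb Z}H^0(Z_0,kA+jL)\Big).$$

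This is projective and birational over $X$. It is covered by the relative spectra of $\bigoplus_jL^j$ over the ample models. Over $S$ we get $T^*S$. At a divisorial contraction we get a smooth chart with weights $(0,1,-1,2)$. At a flip we get the chart $T^*\mathbb C^2$ of Lemma 6.3. Hence $Y$ is smooth and symplectic, and it agrees with $U(S,m)$ in codimension one. ∎

*Proof of Theorem 1.2.* Proposition 5.1 shows that the list is complete. Every entry is a model by Propositions 6.1, 6.2 and 6.4 together with Lemma 4.3. Each configuration has finite automorphism group, so $\mathbb C[X]_1=H^0(S,T_S(-\log\Delta))=0$ and there is no circle action. Each has monodromy, so none is a quiver variety.

The diagrams distinguish all entries except for the pairs $\{\mathsf Q_1(4,0),\mathsf Q_5\}$, $\{\mathsf Q_2(0),\mathsf K(3)\}$ and $\{\mathsf Q_4(a),\mathsf N(a+2)\}$. By Lemma 4.5, a model on $\mathbb P^1\times\mathbb P^1$ is the only model of its singularity. This separates the first two pairs. The same lemma shows that the only models of $\mathsf N(a)$ are the nodal cubic configuration and its dual. Neither contains a weighted conic, which separates the last pair. ∎
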